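\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\sP}{\#\mathrm P}

\begin{document}

\title[The Tutte polynomial at non-real points]
{Idempotents of the Partition Lattice and the Tutte Polynomial at Non-real Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The complexity of approximating the Tutte polynomial $T_G(x,y)$ of a graph is
determined at every non-real algebraic point with $y\neq1$. The problem is
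$\sP$-hard, except on the hyperbola $(x-1)(y-1)=1$ and at four points where
exact evaluation is known to be easy. On the line $y=1$ hardness is proved for
cographic matroids. It is also shown that the zeros of Tutte polynomials of
simple graphs are dense on every complex curve other than this hyperbola and
this line. In particular, all-terminal reliability roots are unbounded, and
both they and flow roots are dense in the whole complex plane. The proofs cut
the algebra of the partition lattice by an idempotent that can be approximated
by graphs.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

Let $G=(V,E)$ be a connected graph, possibly with multiple edges. For
$A\subset E$ let $\kappa(A)$ be the number of components of $(V,A)$. The
\emph{Tutte polynomial} of $G$ is
\[
 T_G(x,y)=\sum_{A\subset E}(x-1)^{\kappa(A)-1}(y-1)^{|A|-|V|+\kappa(A)}.
\]
Up to elementary factors it is the chromatic polynomial on the line $y=0$, the
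flow polynomial on the line $x=0$, and the all-terminal reliability polynomial
on the line $x=1$. Throughout, $q=(x-1)(y-1)$, and a point $(x,y)\in\C^2$ is
\emph{non-real} if it lies outside $\R^2$.

Two questions about non-real points have received sustained attention. The
first is computational. Jaeger, Vertigan and Welsh \cite{JVW} proved that exact
evaluation at an algebraic point is $\sP$-hard, except on the hyperbola $q=1$
and at eight points, where it takes polynomial time. Four of the eight are
non-real. We call them the \emph{exceptional points}:
\[
 (i,-i),\quad(-i,i),\quad(\omega,\omega^2),\quad(\omega^2,\omega),
 \qquad\text{where }\omega=e^{2\pi i/3}.
\]
The corresponding classification for approximate evaluation has been pursued
one family of points at a time. Real points were studied by Goldberg and Jerrum
\cite{GJ08,GJ14}. At non-real points, hardness is known for the Jones polynomial
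in a range of cases \cite{Kuperberg}, for $q=2$ \cite{GoldbergGuo}, for integers
$q\geq3$ and some further real values of $q$ \cite{GGH}, on the line $y=0$
\cite{BHR}, and on the part $|y|>1$ of the line $x=1$ \cite{BPR}. These results
leave open, for example, the reliability polynomial with $|y|<1$.

The second question concerns zeros. Sokal \cite{Sokal04} proved that chromatic
roots are dense in $\C$. Reliability roots, taken as values of the edge failure
probability, appeared to behave very differently. Brown and Colbourn
\cite{BrownColbourn} conjectured that they lie in the closed unit disc, and
Wagner \cite{Wagner} proved this for series-parallel graphs. Royle and Sokal
\cite{RoyleSokal} found roots slightly outside the disc, Brown and Mol
\cite{BrownMol} reached modulus about $1.113$, and Bencs, Piombi and Regts
\cite{BPR} found roots outside the disc with essentially arbitrary argument. The
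question whether reliability roots are bounded is raised in \cite{BrownMol}, and
to our knowledge it has remained open.

Both questions are answered here. Theorem \ref{hardness} shows that, at every
non-real algebraic point with $y\neq1$, approximation is $\sP$-hard whenever
exact evaluation is. This holds for the modulus, up to any constant factor, and
for the argument, up to any error less than $\pi/2$. Theorem \ref{density} shows
that zeros are dense on every complex curve not contained in $q=1$ or $y=1$. In
particular, reliability roots of simple graphs are dense in $\C$. On the line
$y=1$ we obtain both conclusions for cographic matroids, which completes the
hardness statement for regular matroids. We do not settle that line for graphs.

The method has a parallel in Saliola's study of the face semigroup algebra of a hyperplane
arrangement \cite{Saliola}. There the algebra is decomposed by orthogonal
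idempotents indexed by the intersection lattice. A face annihilates each
idempotent whose flat does not contain it, and a suitable sum of idempotents
cuts out the algebra of a smaller arrangement. We work in a commutative
setting, for the braid arrangement. The Tutte polynomial is a linear
functional on the algebra of the partition lattice, and cutting by one
particular idempotent lowers $q$ by an integer. For the chromatic polynomial
this is the device of joining a graph to a clique, used in \cite{Sokal04} and
\cite{BHR}. The point here is that the idempotent is an exponentially fast limit
of graphs as soon as some edge weight of modulus less than $1$ can be simulated.
This makes the device available precisely where series and parallel composition
are stuck. The use of theta graphs to produce zeros is from \cite{Sokal04}. The
reduction from counting minimum cuts by locating the root of an affine function
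is from \cite{GJ14}, and complex versions of such root searches appear in
\cite{GoldbergGuo,BGGS,GGH,BHR}.

Sections \ref{section: lattice} and \ref{section: graphs} fix notation for the
partition lattice and for weighted graphs. The idempotent is introduced in
Section \ref{section: lowering}. Section \ref{section: reachable} shows that,
after lowering $q$ if necessary, every point under consideration can simulate a
point at which $x$ is non-real and $|x|>1$. Section \ref{section: zeros} deduces
the theorem on zeros and Section \ref{section: complexity} the theorem on
approximation. Some remaining questions are listed in Section
\ref{section: future}.

\section{The Algebra of the Partition Lattice}\label{section: lattice}

The facts recalled in this section are standard. See \cite{Solomon},
\cite{Brown} and \cite[\S4.3]{Saliola}.

\subsection{Primitive Idempotents}
Let $V$ be a finite nonempty set and let $\LL_V$ be the lattice of set
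partitions of $V$, with $Y\leq X$ if $Y$ refines $X$. Write $|X|$ for the number
of blocks of $X$. For distinct $u,v\in V$ let $a_{uv}$ be the partition whose
only nonsingleton block is $\{u,v\}$. The lattice $\LL_V$ is the intersection
lattice of the braid arrangement in $\R^V$, ordered by reverse inclusion. (The
order in \cite{Saliola} is the opposite one. The formulas of this subsection
hold in any finite lattice.)

Let $\C\LL_V$ be the algebra with basis $\LL_V$ and product given by the join.
With $\mu$ the M\"obius function, the elements
$E_X=\sum_{Y\geq X}\mu(X,Y)Y$ form a basis of orthogonal idempotents, and
\begin{equation}\label{idempotents}
 Y=\sum_{X\geq Y}E_X,\qquad
 YE_X=\begin{cases}E_X,&\text{if }Y\leq X,\\0,&\text{otherwise.}\end{cases}
\end{equation}

\subsection{A Family of Functionals}
For $q\in\C$ define a linear map $\tau_q:\C\LL_V\to\C$ by
$\tau_q(X)=q^{|X|-1}$, where $0^0=1$.

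\begin{Lemma}\label{falling}
$\tau_q(E_X)=(q-1)(q-2)\cdots(q-|X|+1)$ for all $X\in\LL_V$.
\end{Lemma}
\begin{proof}
Suppose $q$ is a positive integer. Sorting the maps $V\to\{1,\dots,q\}$ that are
constant on the blocks of $Y$ by their fibres gives
\[
 q^{|Y|}=\sum_{X\geq Y}q(q-1)\cdots(q-|X|+1).
\]
Divide by $q$ and apply M\"obius inversion. Both sides of the resulting identity
are polynomials in $q$, so it holds for all $q$.
\end{proof}

\section{Weighted Graphs}\label{section: graphs}

This section rewrites the Tutte polynomial in terms of $\tau_q$ and recalls the
rules for series and parallel composition (see \cite{Sokal05}). From now on
graphs are connected and have no loops.

\subsection{The Partition Function}
Give each edge $e=uv$ of $G=(V,E)$ a \emph{weight} $y_e\in\C$ and put
$a_e=a_{uv}$. Define
\begin{equation}\label{W}
 W(G)=\tau_q\Big(\prod_{e\in E}\big(1+(y_e-1)a_e\big)\Big)
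 =\sum_{A\subset E}q^{\kappa(A)-1}\prod_{e\in A}(y_e-1).
\end{equation}
Write $W(G;q,y)$ when all the weights equal $y$. If $q=(x-1)(y-1)$, then
\begin{equation}\label{W and T}
 W(G;q,y)=(y-1)^{|V|-1}\,T_G(x,y).
\end{equation}
The \emph{dual} of a weight $u\neq1$, for a given value of $q$, is
\[
 u^*=1+\frac q{u-1}.
\]
Thus $y^*=x$. If $q\neq0$, then $u^*\neq1$ and $u^{**}=u$.

\subsection{Two-terminal Graphs}
A \emph{two-terminal graph} is a graph $H$ with two distinct marked vertices $s$
and $t$. Given weights on its edges, put
\[
 \alpha_H=\sum_{s\not\sim t}q^{\kappa(A)-2}\prod_{e\in A}(y_e-1),\qquad
 \beta_H=\sum_{s\sim t}q^{\kappa(A)-1}\prod_{e\in A}(y_e-1).
\]
The first sum is over the edge sets $A$ that do not connect $s$ to $t$, and the
second is over those that do. If $\alpha_H\neq0$, then $H$ \emph{implements} the
weight $y_H=1+\beta_H/\alpha_H$. In this case
\begin{equation}\label{closing}
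 W(H)=q\alpha_H+\beta_H=\alpha_H(y_H+q-1).
\end{equation}

\begin{Lemma}\label{substitution}
Suppose $H$ implements the weight of an edge $e$ of $G$. Let $G'$ be obtained
from $G$ by replacing $e$ with $H$. Then $W(G')=\alpha_HW(G)$. If $G$ has
terminals, then $\alpha_{G'}=\alpha_H\alpha_G$ and $\beta_{G'}=\alpha_H\beta_G$.
\end{Lemma}
\begin{proof}
Write an edge set of $G'$ as $A\cup B$ with $A\subset E(G)-e$ and
$B\subset E(H)$. If $B$ does not connect the terminals of $H$, then $A\cup B$
has $\kappa(A)+\kappa(B)-2$ components and connects the same vertices of $G$ as
$A$. Otherwise it has $\kappa(A+e)+\kappa(B)-1$ components and connects the same
vertices of $G$ as $A+e$. Summing over $B$ therefore replaces the factor
$1+(y_e-1)a_e$ in \eqref{W} by $\alpha_H+\beta_Ha_e$.
\end{proof}

\begin{Lemma}\label{series parallel}
\leavevmode
\begin{enumerate}
\item Parallel edges of weights $u_1$ and $u_2$ implement $u_1u_2$, with
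$\alpha=1$.
\item Let $u\neq1$ and $\sigma=1+u^*+\dots+(u^*)^{k-1}\neq0$. A path of $k$
edges of weight $u$ implements $1+(u-1)/\sigma$, whose dual is $(u^*)^k$.
\item Let $q\neq0$, $u_1,u_2\neq1$ and $u_1^*u_2^*\neq1$. A path with two edges
of weights $u_1$ and $u_2$ implements the weight whose dual is $u_1^*u_2^*$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (1) follows from $a_e^2=a_e$. In (2) put $v=u-1$. Then $\beta=v^k$ and
$\alpha=\sum_{j<k}\binom kjq^{k-j-1}v^j=v^{k-1}\sigma$. In (3) put $v_i=u_i-1$.
Then $\beta=v_1v_2$ and $\alpha=q+v_1+v_2=v_1v_2(u_1^*u_2^*-1)/q$.
\end{proof}

\section{Lowering the Parameter $q$}\label{section: lowering}

\subsection{Cutting by an Idempotent}
Let $V^+$ be obtained from $V$ by adding $m\geq1$ new elements. Regard $\LL_V$
as a sublattice of $\LL_{V^+}$ by making the new elements singletons. Put
\[
 f=\prod(1-a_{uv})\in\C\LL_{V^+},
\]
where the product is over the pairs $\{u,v\}\subset V^+$ containing at least one
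new element.

\begin{Proposition}\label{corner}
The element $f$ is idempotent, the map $b\mapsto fb$ is an isomorphism from
$\C\LL_V$ onto $f\,\C\LL_{V^+}$, and
\[
 \tau_q(fb)=(q-1)(q-2)\cdots(q-m)\,\tau_{q-m}(b)
 \qquad\text{for all }b\in\C\LL_V.
\]
On the right, $\tau_{q-m}$ is the functional on $\C\LL_V$.
\end{Proposition}
\begin{proof}
Write $E_X^+$ for the idempotents of $\C\LL_{V^+}$. By \eqref{idempotents},
$fE_X^+=E_X^+$ if every new element is a singleton of $X$, and $fE_X^+=0$
otherwise. So $f=\sum_{X\in\LL_V}E_X^+$, and for $Y\in\LL_V$,
\[
 fY=\sum_{X\in\LL_V,\ X\geq Y}E_X^+.
\]
Comparing with \eqref{idempotents} for $\LL_V$ shows that $b\mapsto fb$ sends
$E_X$ to $E_X^+$. This proves the first two claims. A partition $X\in\LL_V$ has
$m$ more blocks when viewed in $\LL_{V^+}$, so Lemma \ref{falling} gives
$\tau_q(E_X^+)=(q-1)\cdots(q-m)\,\tau_{q-m}(E_X)$.
\end{proof}

\subsection{Approximating the Idempotent by Graphs}
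Let $G^+$ be the graph on $V^+$ obtained from $G$ by adding one edge for each
factor of $f$. The number of new edges is $p=m|V|+\binom m2$. Given a
two-terminal graph $H_0$, let $G_N$ be obtained from $G^+$ by replacing each new
edge with $N$ parallel copies of $H_0$.

\begin{Corollary}\label{lowering}
Give every edge the weight $y$. Suppose $H_0$ implements a weight $u$ with
$|u|<1$. Then
\[
 \Big|\alpha_{H_0}^{-Np}\,W(G_N;q,y)-(q-1)\cdots(q-m)\,W(G;q-m,y)\Big|
 \leq2B|u|^N,
\]
where $B=\max(1,|q|)^{|V|+m}(1+|y-1|)^{|E|}\,3^p$.
\end{Corollary}
\begin{proof}
Let $P(z)$ be $W(G^+)$ with weight $y$ on the old edges and weight $z$ on the
new edges. By Lemmas \ref{substitution} and \ref{series parallel},
$W(G_N;q,y)=\alpha_{H_0}^{Np}P(u^N)$. At $z=0$ the new edges contribute the
factor $f$ to \eqref{W}, so Proposition \ref{corner} gives
$P(0)=(q-1)\cdots(q-m)W(G;q-m,y)$. By \eqref{W}, $|P(z)|\leq B$ for $|z|\leq1$.
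The Schwarz lemma now gives $|P(z)-P(0)|\leq2B|z|$.
\end{proof}

\section{Reachable Weights}\label{section: reachable}

Fix a non-real point $(x,y)$ with $y\neq1$. A weight is \emph{reachable} if it
is implemented by a two-terminal graph all of whose edges have weight $y$. Let
$S$ be the set of reachable weights other than $1$. By Lemma \ref{substitution},
the operations of Lemma \ref{series parallel} produce reachable weights from
reachable weights. In particular, a product of elements of $S$ lies in $S$
unless it equals $1$. If $q\neq0$, then the same holds for
$S^*=\{u^*\mid u\in S\}$.

\subsection{Leaving the Unit Disc}

\begin{Lemma}\label{rotation}
Let $z\in\C\setminus\R$. There is an integer $d$ such that, for every
$c\in\C\setminus\{0\}$, any $d$ consecutive powers of $z$ include one that makes
an angle of at most $\pi/3$ with $c$.
\end{Lemma}
\begin{proof}
The powers of $z/|z|$ are either dense in the unit circle or the vertices of a
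regular polygon with at least three sides. So for some $d$ the first $d$ powers
leave no gap longer than $2\pi/3$. Any other $d$ consecutive powers are obtained
from these by a rotation.
\end{proof}

\begin{Lemma}\label{nonreal}
If $q\neq0$, then each of $S$ and $S^*$ contains a non-real number.
\end{Lemma}
\begin{proof}
If $y$ is real, then $x$ is not, and a path of length two implements the
non-real weight $1+(y-1)/(x+1)$. If $x$ is real, then $y$ is not, and
$(y^2)^*=1+(x-1)/(y+1)$ is non-real because $x\neq1$.
\end{proof}

\begin{Lemma}\label{escape}
Suppose $q\neq0$ and $S\cup S^*$ contains a number of modulus greater than $1$.
Then $S^*$ contains a non-real number of modulus greater than $1$.
\end{Lemma}
\begin{proof}
If $S$ contains a real number of modulus greater than $1$, multiply a high power
of it by a non-real element of $S$. The result is a non-real element of $S$ of
modulus greater than $1$. The same argument applies to $S^*$.

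So it suffices to show that a non-real $u\in S$ with $|u|>1$ yields an element
of $S^*$ of modulus greater than $1$. By Lemma \ref{rotation} there are
arbitrarily large $k$ with $|\arg(qu^{-k})|\leq\pi/3$. For large such $k$ we
have $\re\big(q/(u^k-1)\big)>0$, and so $|(u^k)^*|>1$.
\end{proof}

\subsection{An Alternative}
Call $(x,y)$ \emph{admissible} if it is non-real, it is not exceptional,
$y\neq1$ and $q\neq1$.

\begin{Proposition}\label{alternative}
If $(x,y)$ is admissible, then at least one of the following holds.
\begin{enumerate}
\item[(a)] $q\neq0$, and $S^*$ contains a non-real number of modulus greater
than $1$.
\item[(b)] $q$ is not a positive integer, and $S$ contains a number of modulus
less than $1$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Suppose $q=0$. Then $x=1$ and $y$ is non-real, so $\re y^j<0$ for some $j\geq1$.
By Lemma \ref{series parallel} the weight $1+(y^j-1)/k$ is reachable for all
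$k\geq1$. Its modulus is less than $1$ for large $k$, so (b) holds.

Now suppose $q\neq0$ and (a) fails. By Lemma \ref{escape}, both $S$ and $S^*$
lie in the closed unit disc. Note that if $q$ is real, then $x$ and $y$ are both
non-real. There are three cases.

\emph{The case $q=2$.} Here $u^*=(u+1)/(u-1)$ and $u=(u^*+1)/(u^*-1)$. So every
element of $S\cup S^*$ has real part at most $0$. By Lemma \ref{rotation} some
positive power of $x$ has positive real part. This power is not in $S^*$, so it
equals $1$. Hence $|x|=1$, which means $\re y=0$. The same argument gives
$|y|=1$. Therefore $y=\pm i$ and $x=\mp i$. These points are exceptional, so
this case does not occur.

\emph{The case where $q\neq2$ and some $u\in S$ has $|u|<1$.} Since
$(u^k)^*\to1-q$, we have $|1-q|\leq1$. As $q\neq1,2$, it is not a positive
integer, and (b) holds.

\emph{The case where $|u|=1$ for all $u\in S$.} Then $S^*$ lies on the line
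$\Lambda$ of points equidistant from $1$ and $1-q$. Let $z\in S^*$ be non-real.
Then $z^2\in S^*$. The points $z,z^2,z^3$ are not collinear, because
$(z^3-z^2)/(z^2-z)=z$. So $z^3\notin S^*$, and hence $z^3=1$. Thus $\Lambda$
passes through $\omega$ and $\omega^2$, which forces $q=3$. The condition
$|u^*|\leq1$ now reads $\re u\leq-1/2$. Applying it to $y$ and $y^2$, with
$|y|=1$, gives $\re y=-1/2$. So $(x,y)$ is $(\omega,\omega^2)$ or
$(\omega^2,\omega)$, and this case does not occur either.
\end{proof}

\begin{Theorem}\label{reduction}
Let $(x,y)$ be admissible. There exist an integer $m\geq0$ and a two-terminal
graph $H$ with the following properties, where all edges have weight $y$.
\begin{enumerate}
\item $q-m\notin\{0,1\}$.
\item With the parameter $q-m$, the graph $H$ implements a weight $y_H\neq1$
whose dual $x_H=1+(q-m)/(y_H-1)$ is non-real and satisfies $|x_H|>1$.
\item If $m>0$, then $(q-1)\cdots(q-m)\neq0$, and with the parameter $q$ some
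two-terminal graph $H_0$ implements a weight of modulus less than $1$.
\end{enumerate}
\end{Theorem}
\begin{proof}
In case (a) of Proposition \ref{alternative} take $m=0$. In case (b), property
(3) holds for every $m$. The point $\big(x-m/(y-1),\,y\big)$ is non-real and has
parameter $q-m$. For large $m$ it satisfies (1), and its first coordinate has
modulus greater than $1$. Lemma \ref{escape}, applied at this point, gives $H$.
\end{proof}

\section{Zeros}\label{section: zeros}

\subsection{Density on Curves}

\begin{Theorem}\label{density}
Let $x(t)$ and $y(t)$ be holomorphic functions on a domain $\Omega\subset\C$,
not both constant. Suppose that neither $y(t)$ nor $q(t)=(x(t)-1)(y(t)-1)$ is
identically $1$. For every open disc $D\subset\Omega$ there is a simple graph
$G$ such that $T_G(x(t),y(t))$ has a zero in $D$ and is not identically zero.
\end{Theorem}
\begin{proof}
Multiple edges are allowed until the last step.

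\emph{Choice of a disc.} One of $x$ and $y$ is an open map, so the point
$(x(t_0),y(t_0))$ is admissible for some $t_0\in D$. Take $m$, $H$ and, if
$m>0$, $H_0$ from Theorem \ref{reduction}. Put $r(t)=q(t)-m$. Shrink $D$ to a
disc around $t_0$ on whose closure $y\neq1$, $r\notin\{0,1\}$, $\alpha_H\neq0$,
$y_H\neq1$ and $|x_H|>1$, and on whose closure property (3) of that theorem
holds. Until the step that restores $q$, the parameter is $r$. A path of $k$
copies of $H$ implements
\[
 y_k=1+\frac r{x_H^k-1},
\]
which tends to $1$ uniformly on $D$.

\emph{We may assume $x_H$ is not constant.} Suppose first that $r$ is constant.
Then $y$ is not, and $y_H$ is a rational function of $y$. At $y=1$ we have
$\beta_H=0$ and $\alpha_H=r^{|V(H)|-2}\neq0$, so this function takes the value
$1$ there. It takes a different value at $y(t_0)$. So $y_H$ and $x_H$ are not
constant. Suppose next that $r$ is not constant but $x_H$ is. Then $y_k$ is not
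constant. Two parallel copies of the path implement $y_k^2$, whose dual is
$1+(x_H^k-1)/(y_k+1)$. This function is not constant, and for large $k$ its
modulus is at least $2$ on $D$. Replace $H$ by this graph.

\emph{A zero for the parameter $r$.} For large $k$ let $\ell=\Log y_k$. Then
$\ell=r\,x_H^{-k}(1+o(1))$ uniformly on $D$. Choose a segment in $D$ along which
a continuous argument of $x_H$ has nonzero total change. For large $k$ the
argument of $\ell$ changes by more than $2\pi$ along it. Fix such a $k$. Then
$\ell$ is not constant, and $\re\ell(t_1)=0$ for some $t_1\in D$.

Choose a small circle in $D$ around $t_1$ on which $\ell\neq\ell(t_1)$. Let $b$
be a branch of $\log(1-r)$ on $D$. For each $n\geq1$ choose an integer $j$ with
$|n\ell(t_1)-2\pi ij|\leq\pi$, and put
\[
 g=n\ell-b-2\pi ij
  =n\big(\ell-\ell(t_1)\big)+\big(n\ell(t_1)-2\pi ij-b\big).
\]
For large $n$ the first term on the right dominates the second on the circle. By
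Rouch\'e's theorem $g$ has a zero inside the circle, and it has none on the
circle. Let $\Theta$ consist of $n$ parallel copies of the path of $k$ copies of
$H$. By \eqref{closing},
\[
 W(\Theta;r,y)=\alpha_\Theta\,(y_k^n+r-1)=\alpha_\Theta\,(1-r)(e^g-1),
\]
and $\alpha_\Theta$ has no zero on $D$. So $W(\Theta;r,y)$ has a zero in $D$ and
is not identically zero.

\emph{Restoring $q$.} If $m=0$, take $G=\Theta$. Otherwise form the graphs
$\Theta_N$ of Corollary \ref{lowering}. Up to factors with no zero on $D$, the
functions $W(\Theta_N;q,y)$ converge uniformly on $D$ to $W(\Theta;r,y)$. By
Hurwitz's theorem, for large $N$ they have a zero in $D$ and are not identically
zero. By \eqref{W and T} the same is true of the Tutte polynomial of $\Theta_N$.

\emph{Simple graphs.} Let $k=3$ if $x$ is identically $-1$, and let $k=2$
otherwise. Shrink the given disc so that $\sigma=1+x+\dots+x^{k-1}$ and $y-1$
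have no zero on it. The functions $x^k$ and $1+(y-1)/\sigma$ satisfy the
hypotheses of the theorem there, with the same $q$. Let $G$ be the graph that
the previous steps provide for them. Replacing every edge of $G$ by a path of
length $k$ gives a simple graph. By Lemmas \ref{substitution} and
\ref{series parallel} it has the required property.
\end{proof}

\subsection{Reliability Roots and Flow Roots}
If the edges of $G$ fail independently with probability $t$, then the
probability that $G$ remains connected is
\[
 \operatorname{Rel}_G(t)=t^{|E|-|V|+1}(1-t)^{|V|-1}\,T_G(1,1/t).
\]
The flow polynomial of $G$ is $(-1)^{|E|-|V|+1}T_G(0,1-t)$. Theorem
\ref{density} applies to both curves.

\begin{Corollary}\label{reliability}
The roots of the reliability polynomials of simple graphs are dense in $\C$. In
particular they are unbounded. The roots of the nonzero flow polynomials of
simple graphs are also dense in $\C$.
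\end{Corollary}

\begin{Remark}
For reliability roots with $|t|>1$ the graphs are easy to describe if multiple
edges are allowed. Take $n$ paths of length $k$ with common endpoints, and join
one further vertex to every vertex by $N$ parallel edges. This is the
construction above with $m=1$ and with $H$ and $H_0$ single edges. The condition
$|y_k|=1$ becomes
\[
 \re\Big(\frac{2t-1}{t-1}\Big)^k=\frac32.
\]
Letting $N$ and then $n$ grow, the roots accumulate at every point of this curve
outside the closed unit disc.
\end{Remark}

\section{The Complexity of Approximation}\label{section: complexity}

\subsection{Estimates and Reductions}
Let $z\in\C$. A \emph{modulus estimate} of $z$ with error $K>1$ is a rational
number $R$ with $|z|/K\leq R\leq K|z|$. An \emph{argument estimate} of $z$ with
error $\rho>0$ is a rational number within $\rho$ of some argument of $z$. If
$z=0$, any number is an argument estimate.

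Call a pair $(q,y)$ of algebraic numbers \emph{hard} if both of the following
problems are $\sP$-hard under polynomial-time Turing reductions, for every fixed
$K>1$ and every fixed $\rho<\pi/2$: given $G$, find a modulus estimate of
$W(G;q,y)$ with error $K$; given $G$, find an argument estimate of $W(G;q,y)$
with error $\rho$. Since $K$ and $\rho$ are arbitrary, a reduction is allowed to
enlarge them slightly.

We use the usual lower bound for algebraic numbers. For fixed algebraic $q$ and
$y$ there is a constant $\Gamma>1$ such that
\begin{equation}\label{liouville}
 W(G;q,y)=0\quad\text{or}\quad|W(G;q,y)|\geq\Gamma^{-|E|}.
\end{equation}
Indeed, choose a positive integer $d$ such that $dq$ and $dy$ are algebraic
integers. Then $d^{2|E|}W(G;q,y)$ is an algebraic integer, its conjugates are
bounded by an exponential in $|E|$, and its norm has modulus at least $1$ unless
it vanishes. The same bound holds for $\alpha_H$ and $\beta_H$. If $H$ is built
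by series and parallel composition, then $\alpha_H$ and $\beta_H$ can be
computed exactly in $\Q(q,y)$ in polynomial time. So dividing by them, when they
are nonzero, adds an arbitrarily small error to an estimate.

\begin{Lemma}\label{transfer}
Let $q$ and $y$ be algebraic, and give all edges the weight $y$.
\begin{enumerate}
\item If $H$ implements $u$ and $(q,u)$ is hard, then $(q,y)$ is hard.
\item Suppose $(q-1)\cdots(q-m)\neq0$ and $H_0$ implements a weight of modulus
less than $1$. If $(q-m,y)$ is hard, then $(q,y)$ is hard.
\end{enumerate}
\end{Lemma}
\begin{proof}
For (1), replace every edge of $G$ by $H$. The partition function of the new
graph is $\alpha_H^{|E|}W(G;q,u)$.

For (2), let $w=W(G;q-m,y)$ and let $\Gamma$ be the constant in
\eqref{liouville} for the pair $(q-m,y)$. Fix a small constant $\gamma>0$. Since
$m$ is fixed, the bound $B$ in Corollary \ref{lowering} is exponential in $|E|$.
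So for some $N=O(|E|)$ the number
\[
 \tilde w=\frac{W(G_N;q,y)}{\alpha_{H_0}^{Np}\,(q-1)\cdots(q-m)}
\]
satisfies $|\tilde w-w|\leq\gamma\Gamma^{-|E|}$. If $w\neq0$, then
$|\tilde w/w-1|\leq\gamma$, so an estimate of $\tilde w$ is an estimate of $w$
with slightly larger error. If $w=0$, nothing is required of an argument
estimate. For the modulus, note that $|\tilde w|\leq\gamma\Gamma^{-|E|}$ if
$w=0$, and $|\tilde w|\geq(1-\gamma)\Gamma^{-|E|}$ otherwise. For small $\gamma$
a modulus estimate of $\tilde w$ tells these cases apart, and we return $0$ in
the first.
\end{proof}

\subsection{Implementing Arbitrary Weights}

\begin{Lemma}\label{net}
Fix algebraic numbers $q\neq0$ and $y\neq1$ such that $x=y^*$ is non-real and
$|x|>1$. Given $z\in\Q(i)$ and a rational $\varepsilon\in(0,1)$, written in
binary, one can construct in polynomial time a parallel composition $H$ of paths
that implements a weight with $|y_H-z|\leq\varepsilon$.
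\end{Lemma}
\begin{proof}
A path of length $k$ implements $1+q/(x^k-1)$. Let $\ell_k$ be the principal
logarithm of this weight. Fix $k_0$ such that, for $k\geq k_0$, the ratio
$\ell_k/(qx^{-k})$ has modulus between $1/2$ and $2$ and argument at most
$\pi/15$ in absolute value.

Let $\zeta\neq0$ and put $\theta=\min(1,|\zeta|)$. Let $k_1\geq k_0$ be least
with $2|q||x|^{-k_1}\leq\theta/4$. By Lemma \ref{rotation}, applied to $1/x$,
there is $k$ with $k_1\leq k<k_1+d$ such that $\ell_k$ makes an angle of at most
$2\pi/5$ with $\zeta$. Moreover $c\theta\leq|\ell_k|\leq\theta/4$, where $c>0$
depends only on $q$ and $x$. Since $2\cos(2\pi/5)-1/4>1/3$,
\[
 |\zeta-\ell_k|^2\leq|\zeta|^2-\tfrac13|\zeta||\ell_k|,
 \qquad\text{and so}\qquad
 |\zeta-\ell_k|\leq|\zeta|-\tfrac c6\,\theta.
\]
Note that $k=O(1+\log(1/\theta))$.

Put $z'=z$ if $|z|\geq\varepsilon/4$, and $z'=\varepsilon/4$ otherwise. Put
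$\delta=\varepsilon/(4+4|z'|)$. Start with $\zeta=\Log z'-\ell_{k_0}$ and
repeatedly subtract an $\ell_k$ as above, until $|\zeta|\leq\delta$. This takes
$O(1+|\Log z'|+\log(1/\delta))$ steps. The inequality leaves room for rounding:
it is enough to compute the numbers $|\zeta-\ell_k|$ to within a small constant
multiple of $\delta$ and to choose the smallest.

Let $H$ be the parallel composition of the paths used, including the first. Then
$y_H=z'e^{-\zeta}$, so $|y_H-z'|\leq2|z'|\delta\leq\varepsilon/2$. Finally,
$|z'-z|\leq\varepsilon/2$.
\end{proof}

\subsection{Counting Minimum Cuts}
Provan and Ball \cite{ProvanBall} proved that the following problem is
$\sP$-complete: given a graph and two vertices $s$ and $t$, count the edge sets
of minimum size whose removal separates $s$ from $t$.

\begin{Proposition}\label{base case}
Let $q\notin\{0,1\}$ and $y\neq1$ be algebraic. If $x=y^*$ is non-real and
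$|x|>1$, then $(q,y)$ is hard.
\end{Proposition}
\begin{proof}
Let $G$ be an instance of the cut problem with $n$ edges. We may assume that $G$
is connected and has no loops. Let $k\geq1$ be the size of a minimum cut, which
can be found in polynomial time. Let $C\leq2^n$ be the number of minimum cuts.

\emph{Encoding $C$ as a root.} Put $Q=\max(1,|q|)$. By Lemma \ref{net},
construct a two-terminal graph $J$ implementing a weight $1+M$, where
$|M|=2^{O(n)}$ and
\[
 \eta=\frac{(2Q)^n}{|M|}\leq\gamma\,2^{-n-5}.
\]
Here $\gamma\leq1$ is a small positive constant. Let $\alpha$ and $\beta$ be the
invariants of $G$, with terminals $s$ and $t$, when all its edges have weight
$1+M$. The complement of a minimum cut has exactly two components. Separating
the terms of highest degree in $M$ therefore gives
\[
 \beta=M^n(1+\varepsilon_1),\qquad\alpha=M^{n-k}(C+\varepsilon_2),
 \qquad|\varepsilon_1|,|\varepsilon_2|\leq\eta.
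\]
Hence $\alpha+\beta=M^n(1+\varepsilon_3)$ with $|\varepsilon_3|\leq3\eta$. Put
$\xi=(1-q)\alpha/(\alpha+\beta)$. Then
\[
 \Big|\frac{M^k\xi}{1-q}-C\Big|
 =\frac{|\varepsilon_2-C\varepsilon_3|}{|1+\varepsilon_3|}
 \leq2^{n+3}\eta\leq\frac14.
\]
So $|\xi|\leq|1-q|$, and $C$ is determined by rounding once $\xi$ is known to
within $|1-q||M|^{-k}/8$.

Replace every edge of $G$ by $J$, and attach between $s$ and $t$ a graph $H$
from Lemma \ref{net}. By Lemma \ref{substitution}, the partition function of the
resulting graph is
\[
 \alpha_J^n\,\alpha_H\big((\alpha+\beta)y_H+(q-1)\alpha\big)
 =\alpha_J^n\,\alpha_H\,M^n(1+\varepsilon_3)\,(y_H-\xi).
\]
The factor $\alpha_J^n\alpha_HM^n$ is known and nonzero, and $\varepsilon_3$ is
as small as we wish. So one call to the oracle gives either a modulus estimate
of $y_H-\xi$ with a fixed integer error $K$, or an argument estimate with a
fixed error $\varphi\in[\pi/4,\pi/2)$.

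Suppose $\xi$ is known to lie in a disc with centre $c\in\Q(i)$ and radius $R$.
We show how to shrink $R$ by a constant factor. Polynomially many repetitions
then determine $C$.

\emph{Using modulus estimates.} Put $h=R/(16K^2)$. Consider the points of the
square grid of mesh $h$ that lie within $2R$ of $c$. Their number is bounded by
a constant. Implement each of them to within $h$ and estimate its distance to
$\xi$. One of the implemented weights is within $2h$ of $\xi$. So the weight
with the smallest estimate is within $2K^2h=R/8$ of $\xi$, and the corresponding
grid point is within $R/2$ of $\xi$.

\emph{Using argument estimates.} Implement a weight $u$ within $\lambda R$ of
$c$, where $\lambda>0$ is a small constant. Put $R'=(1+\lambda)R$. The estimate
of $\arg(u-\xi)$ places $\xi$ in a sector with vertex $u$, radius $R'$ and
half-angle $\varphi$. Consider the point on the axis of the sector at distance
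$R'\cos\varphi$ from $u$. Its distance to the vertex is at most
$R'\sin\varphi$. Its squared distance to any point of the arc is at most
\[
 R'^2(1+\cos^2\varphi-2\cos^2\varphi)=R'^2\sin^2\varphi.
\]
By convexity the whole sector lies within $R'\sin\varphi$ of this point. Round
the point to within $\lambda R$. The new radius is
$\big((1+\lambda)\sin\varphi+\lambda\big)R$, and the factor is less than $1$ for
small $\lambda$.
\end{proof}

\subsection{The Classification}

\begin{Theorem}\label{hardness}
Let $(x,y)$ be a non-real point with algebraic coordinates and $y\neq1$. If
$(x-1)(y-1)=1$, or if $(x,y)$ is exceptional, then $T_G(x,y)$ can be computed
exactly in polynomial time. Otherwise each of the following is $\sP$-hard:
\begin{enumerate}
\item approximating $|T_G(x,y)|$ within a factor $K$, for any fixed $K>1$;
\item approximating the argument of $T_G(x,y)$ within $\rho$, for any fixed
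$\rho<\pi/2$.
\end{enumerate}
\end{Theorem}
\begin{proof}
The first statement is from \cite{JVW}. Otherwise $(x,y)$ is admissible. Take
$m$ and $H$ from Theorem \ref{reduction}. The pair $(q-m,y_H)$ is hard by
Proposition \ref{base case}. By Lemma \ref{transfer} so is $(q-m,y)$, and then
so is $(q,y)$. Now use \eqref{W and T}.
\end{proof}

\begin{Remark}
For fixed $\delta>0$, the factor $K$ may be replaced by $2^{|E|^{1-\delta}}$.
Gluing $N$ copies of $G$ at a vertex raises $T_G$ to the power $N$. For
$N\geq|E|^{1/\delta}$, the $N$th root of such an approximation is within a
factor $2$ of $|T_G(x,y)|$.
\end{Remark}

\begin{Corollary}
Approximating the modulus or the argument of the reliability polynomial, or of
the flow polynomial, is $\sP$-hard at every non-real algebraic number.
\end{Corollary}

The cographic matroid of $G$ has Tutte polynomial $T_G(y,x)$. So the results on
the line $x=1$ carry over to the line $y=1$.

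\begin{Corollary}
For cographic matroids $M$, approximating the modulus or the argument of
$T_M(x,1)$ is $\sP$-hard for every non-real algebraic $x$, and the roots of the
polynomials $T_M(x,1)$ are dense in $\C$. Consequently, for regular matroids,
approximation is $\sP$-hard at every non-real algebraic point that is not
exceptional and has $q\neq1$.
\end{Corollary}

\section{Future Directions}\label{section: future}

For graphs, the line $y=1$ is not covered by Theorems \ref{density} and
\ref{hardness}. There $T_G(x,1)$ is the generating function of spanning forests.
Its non-real points with $|x|>1$ are hard by \cite{BPR} and planar duality. For
$|x|\leq1$ our argument needs the dual of the graph $G_N$, which is usually not
graphic. We do not know whether the roots of the polynomials $T_G(x,1)$ come
arbitrarily close to $0$.

The graphs $G_N$ are usually not planar either, and they have vertices of large
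degree. It would be interesting to know whether reliability roots are bounded
for planar graphs, or for graphs of bounded degree.

Nothing here applies to real points, where the picture is different. The sign of
the Tutte polynomial is trivial on large real regions \cite{GJ14}, and efficient
approximation is possible at some points where exact evaluation is hard, such as
$(0,2)$ \cite{ChenLiu}. Lowering $q$ keeps the strip $x\geq1$, $-1\leq y<0$
inside itself, so that strip will need a different idea.

\end{document}
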